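\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem*{question*}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bS{\mathbb{S}}
\def\bD{\mathbb{D}}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}

\title{On $T$-structures and the minimal volume of exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A homotopy sphere of even dimension has positive minimal volume. We prove that every homotopy sphere of odd dimension carries a polarized $T$-structure, and therefore has minimal volume zero. This is a case of a general criterion, stated in terms of complex bordism, for a simply connected manifold to collapse with bounded curvature. The main tools are a family of circle actions defined by the singular value decomposition, and a surgery theorem for spheres that cross the walls of a $T$-structure.
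\end{abstract}
\maketitle

\section{Introduction}

The \emph{minimal volume} of a closed smooth manifold is the infimum of the volumes of its Riemannian metrics with sectional curvature between $-1$ and $1$. Gromov \cite{Gromov} introduced this invariant and bounded it from below by the Euler characteristic, the Pontryagin numbers and the simplicial volume. All of these vanish for a simply connected manifold of odd dimension, and it is an old question whether the minimal volume of such a manifold is always zero. Paternain and Petean \cite{PP} studied it in dimension five.

The question arises already for manifolds homeomorphic to a sphere. A homotopy sphere of odd dimension that bounds a parallelizable manifold is a Brieskorn sphere \cite{Brieskorn}, so it collapses along a circle action without fixed points. The other homotopy spheres are detected by the cokernel of the $J$-homomorphism \cite{KM}, and in general neither an explicit description nor a circle action is known for them. We answer the question for all homotopy spheres.

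\begin{atheorem}\label{thm:spheres}
A smooth homotopy sphere has minimal volume zero if and only if its dimension is odd.
\end{atheorem}

\subsection{Complex boundaries}
Let $\xi$ be a real vector bundle over a finite complex $B$. A \emph{$\xi$-manifold} is a manifold $M$ with a map $f\colon M\to B$ and a stable isomorphism $\nu_M\cong f^*\xi$, where $\nu_M$ is the stable normal bundle. We call a closed $\xi$-manifold a \emph{complex boundary} if it bounds a compact manifold $W$ such that $f$ extends to a map $F\colon W\to B$ and the isomorphism extends to a stable isomorphism
\[
  \nu_W\cong F^*\xi\oplus\eta,
\]
where $\eta$ is a complex vector bundle trivialized over $M$. By the Pontryagin--Thom construction, this means that the class of $M$ in the homotopy of the Thom spectrum $B^\xi$ lies in the kernel of the Hurewicz map $\pi_*(B^\xi)\to MU_*(B^\xi)$.

A polarized $T$-structure is a system of commuting local circle actions without fixed points (Definition \ref{def:polarized}), and its existence forces the minimal volume to vanish. Theorem \ref{thm:spheres} is deduced from the following criterion.

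\begin{atheorem}\label{thm:main}
Let $M$ be a closed simply connected $\xi$-manifold of dimension $2m-1\geq 7$ such that $f\colon M\to B$ is $(m-1)$-connected. If $M$ is a complex boundary, then it admits a polarized $T$-structure and has minimal volume zero.
\end{atheorem}

Complex bordism vanishes in odd degrees, so the hypothesis is often automatic. We record two instances.

\begin{acorollary}\label{cor:framed}
Every closed $(m-2)$-connected stably parallelizable manifold of dimension $2m-1\geq 7$ has minimal volume zero.
\end{acorollary}

\begin{acorollary}\label{cor:stein}
Let $X$ be a compact simply connected manifold of dimension $2m\geq 8$ built from handles of index at most $m$, for example a simply connected Stein domain. Then $\partial X\#\Sigma$ has minimal volume zero for every homotopy $(2m-1)$-sphere $\Sigma$.
\end{acorollary}

A complex boundary satisfies $f_*[M]=0$. Hence Theorem \ref{thm:main} does not reach every simply connected manifold of odd dimension, and we do not settle the general question. The following is a natural next case.

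\begin{question*}
Does Theorem \ref{thm:main} remain true if one only assumes that $f_*[M]$ vanishes in $H_{2m-1}(B;\bZ)$?
\end{question*}

\subsection{Techniques}
On a sphere of complex matrices, rotating the phases of the $j$ largest singular values defines a local circle action, and these actions commute. They are modelled on the circles normal to the boundary divisors of the space of complete collineations. A complex null-bordism maps to a Grassmannian, and this allows us to pull the actions back to a manifold $N$ that is $\xi$-bordant to $M$. We make $N\to B$ highly connected by surgery on one stratum at a time, in the manner of Browder and Quinn \cite{BQ}. As in Kreck's modified surgery \cite{Kreck}, $M$ is then obtained from $N$ by a single round of surgeries on $(m-1)$-spheres.

Paternain and Petean \cite{PP} proved that $T$-structures survive connected sums and certain surgeries on spheres transverse to a single circle action. Our spheres pass through the domains of several actions and may meet an orbit twice. Theorem \ref{thm:surgery} deals with both difficulties by creating a new circle action around the spheres. Its last step is a variant of the connected sum construction of \cite{Gromov,PP}.

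\section{Surgery on $T$-structures}

This section recalls $T$-structures and proves the surgery theorem. The circle is identified with $\bR/\bZ$ or with the unit complex numbers. For a set of indices $I$ we write $T^I=(\bR/\bZ)^I$, and $\theta_I$ denotes the part of a tuple $\theta$ indexed by $I$.

\subsection{Polarized and free $T$-structures}

\begin{definition}\label{def:polarized}
A \emph{polarized $T$-structure} on a closed manifold is a finite open cover, with a smooth circle action without fixed points on each of its members, such that
\begin{itemize}
\item[(i)] the intersection of any two members is invariant under both actions, and the actions commute there;
\item[(ii)] on each multiple intersection, the dimension of the orbits of the resulting torus action is locally constant.
\end{itemize}
\end{definition}

\begin{theorem}[{\cite[Appendix 2]{Gromov}, \cite[Theorem 3.1]{CG}}]\label{thm:CG}
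A closed manifold with a polarized $T$-structure has minimal volume zero.
\end{theorem}

Condition (ii) is often stated with a constant dimension. The curvature estimate behind Theorem \ref{thm:CG} is local, so this makes no difference.

We will use a more rigid notion. Let $\mu=(\mu_1,\ldots,\mu_\rho)$ be continuous non-negative functions on a manifold $N$, without a common zero, each smooth where it is positive. For $0\leq t<1$ put
\[
 U_i(t)=\{\mu_i>(1-t)\max\nolimits_j\mu_j\},\qquad
 \bar U_i(t)=\{\mu_i\geq(1-t)\max\nolimits_j\mu_j\}.
\]
For a non-empty set $I\subset\{1,\ldots,\rho\}$, let $N_I=\bigcap_{i\in I}\bar U_i(0)$. Near $N_I$ there is a smooth map
\[
 v_I=(\log\mu_i)_{i\in I}\quad\text{with values in}\quad \bR^I/\bR(1,\ldots,1)\cong\bR^{|I|-1}.
\]
We call $\mu$ \emph{regular} if each $v_I$ is a submersion at the points of $N_I$. In that case $N_I$ is a manifold with corners of codimension $|I|-1$, and its interior is $N_I^\circ=N_I\setminus\bigcup_{j\notin I}N_j$.

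\begin{definition}
A \emph{free $T$-structure with $\rho$ circles} on $N$ consists of a regular $\mu$ and, for some $t>0$, a smooth circle action on each $U_i(t)$. The actions must preserve all the functions $\mu_j$, and on each $\bigcap_{i\in I}U_i(t)$ they must commute and define a free action of $T^I$.
\end{definition}

\begin{theorem}\label{thm:surgery}
Let $N$ be a closed manifold of dimension $2m-1\geq 7$ with a free $T$-structure with $m-2$ circles. Every manifold obtained from $N$ by surgery on finitely many disjoint framed $(m-1)$-spheres admits a polarized $T$-structure.
\end{theorem}

For the rest of the paper, $n=2m-1$ and $\rho=m-2$. In this section $X_i$ is the generator of the $i$th circle action, $S\subset N$ is the union of the framed spheres, and $S_I=S\cap N_I$. A framed isotopy of $S$ does not change the result of the surgery.

\subsection{The position of the spheres}
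We need the following form of the compression theorem of Gromov \cite[2.4.5]{PDR} and Rourke--Sanderson \cite{RS}.

\begin{theorem}\label{thm:compression}
Let $S\subset N$ be a closed submanifold with a normal framing $u_1,\ldots,u_m$. Let $Y_1,\ldots,Y_\rho$, with $\rho<m$, be pointwise independent vector fields near $S$. Suppose that along $S$ they are homotopic to $u_1,\ldots,u_\rho$ through $\rho$-frames in $TN$. Then there is a $C^0$-small isotopy of the framed submanifold after which $u_i=Y_i$ for $i\leq\rho$.
\end{theorem}

To obtain this form, extend the homotopy of frames to a homotopy of automorphisms of $TN|_S$. Then apply the approximate integration theorem \cite[Theorem 4.4.1]{EM} to the induced tangential homotopy of the thickening $S\times\bR$ of $S$ in the direction $u_m$.

A \emph{double pair} is a pair of distinct points of some $S_I$ that lie in the same $T^I$-orbit.

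\begin{lemma}\label{lem:position}
After a framed isotopy, $S$ has a tubular neighbourhood $e$, defined near $S\times\{0\}$ in $S\times\bR^\rho\times\bC$, that induces the framing up to homotopy and has the following properties in the coordinates $(s,\theta,w)$.
\begin{itemize}
\item[(a)] Near $S_i\times\{0\}$, the map $e$ takes $\partial/\partial\theta_i$ to $X_i$.
\item[(b)] Near $S_I\times\{0\}$, we have $v_I(e(s,\theta,w))=v_I(s)$.
\item[(c)] There are finitely many double pairs, and they are disjoint. A double pair $\{p,p'\}$ for the set $I$ lies in $N_I^\circ$, and its orbit has an invariant neighbourhood with coordinates
\[
 (\theta_I,v,x,y)\in T^I\times\bR^{|I|-1}\times\bR^{m-|I|}\times\bR^{m-|I|}
\]
in which $T^I$ acts by translation and $v=v_I$. There $S$ consists of the sheet $\{\theta_I=0,\ y=0\}$ through $p$ and a sheet $\{\theta_I=\phi(v),\ x=0\}$ through $p'$. On these two sheets,
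\begin{align*}
 e((v,x),\theta,w)&=(\theta_I,\ v,\ x,\ (\theta_{I^c},w)),\\
 e((v,y),\theta,w)&=(\phi(v)+\theta_I,\ v,\ (\theta_{I^c},w),\ y).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Choose vector fields $Y_1,\ldots,Y_\rho$ on $N$ with $Y_i=X_i$ near $N_i$. The prescribed fields are independent, and linear dependence is a condition of codimension $n-\rho+1>\dim S$. Thus a general choice is independent along $S$. The Stiefel manifold $V_\rho(\bR^n)$ is $m$-connected, so any two $\rho$-frames along $S$ are homotopic. By Theorem \ref{thm:compression} we may assume that the $i$th framing vector is $X_i$ near $S_i$. This can be maintained under $C^1$-small perturbations of $S$.

Perturb $S$ so that each $v_I|_S$ is a submersion along $S_I$. The projection $S_I\to N_I/T^I$ is then an immersion from dimension $m-|I|$ to dimension $2(m-|I|)$. For $I\subset J$, the set
\[
 \{(q,\theta\cdot q)\mid q\in N_J^\circ,\ \theta\in T^I\}\subset N\times N
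\]
is a submanifold of dimension $n+1+|I|-|J|$. By multijet transversality, we may assume that the pairs of distinct points of $S$ meet it transversely, hence in dimension $|I|-|J|$. Likewise, the triples of distinct points of $S$ in one $T^I$-orbit of $N_I^\circ$ have expected dimension $|I|-m<0$, and we may assume that there are none. So each immersion $S_I\to N_I/T^I$ has only transverse double points, all in the interior. By compactness they are finite in number.

Let $\{p,p'\}$ be a double pair. In the quotient by $T^I$ of a neighbourhood of its orbit, the two sheets of $S$ are transverse within each level set of $v_I$. Hence there are coordinates $(v,x,y)$ in which they are $\{y=0\}$ and $\{x=0\}$. Each sheet is a section of the principal $T^I$-bundle over its image, and over $\{x=y=0\}$ the two sections differ by a function $\phi(v)$. Translate the second section by $-\phi(v)$. The two sections then agree where both are defined, so they extend to one local section. This gives the coordinates in (c).

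Define $e$ near $p$ and $p'$ by the formulas in (c). After reflecting one of the coordinates of $x$ or $y$ if necessary, the framing can be deformed near these points to the one induced by $e$, keeping the vectors $X_i$, $i\in I$.

It remains to extend $e$, which we do over neighbourhoods of the sets $S_I$ by descending induction on $|I|$. Near $S\cap N_I^\circ$, the local flows of the fields $X_i$, $i\in I$, have a smooth quotient. This quotient contains a neighbourhood of $S\cap N_I^\circ$ in $S$ as a framed submanifold, on which $v_I$ is a submersion. To give $e$ there with properties (a) and (b) is to give a framed tubular neighbourhood in the quotient, with fibres in the level sets of $v_I$, together with a lift to $N$ that passes through $S$. These data are already given near the deeper strata and the double pairs. They extend by the relative tubular neighbourhood theorem, applied along the level sets of $v_I$.
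\end{proof}

\subsection{A circle action around the spheres}
The rotation of the coordinate $w$ commutes with the given actions. We now let it take their place near a parallel copy of $S$.

\begin{proposition}\label{prop:engulf}
The manifold $N$ has a polarized $T$-structure with the following properties. One member of the cover is $S\times S^1\times\Int D^{m-1}$, with the rotation of $S^1$. The subset $S\times S^1\times\frac12D^{m-1}$ meets no other member. The submanifold $S\times\{1\}\times\{0\}$, with its product framing, is framed isotopic to $S$.
\end{proposition}

\begin{proof}
\emph{Step 1: spreading $e$ along the orbits.}
Shrink the charts of Lemma \ref{lem:position}(c) so that they are disjoint, have the form $\{|v|,|x|,|y|<2r\}$, and have closures that miss $N_j$ for $j\notin I$. Choose $\epsilon>0$ so small that:
\begin{itemize}
\item the $i$th action is defined near $\bar U_i(2\epsilon)$;
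\item (a) holds near $S\cap\bar U_i(2\epsilon)$, and (b) holds near $S\cap\bigcap_{i\in I}\bar U_i(2\epsilon)$;
\item each chart misses $\bar U_j(2\epsilon)$ for $j\notin I$.
\end{itemize}
In a chart, each of the sets $U_i(t)$ and $\bar U_i(t)$ with $t\leq2\epsilon$ is then described by a condition on $v$ alone. Put
\[
 K(t,\delta)=\{(s,\theta)\in S\times T^\rho\mid \text{for each $i$, either $s\in\bar U_i(t)$ or $|\theta_i|\leq\delta$}\}.
\]
By (a), the map $e$ extends to a neighbourhood of $K(2\epsilon,0)\times\{0\}$ in $S\times T^\rho\times\bC$. Near a point over $s_0\in S$ the extension is
\[
 \hat e(s,\theta,w)=\theta_I\cdot e(s,\theta_{I^c},w),\qquad I=\{i\mid s_0\in\bar U_i(2\epsilon)\}.
\]
It is a local diffeomorphism. The actions preserve $\mu$, so by (b), after shrinking the neighbourhood,
\begin{equation}\label{eq:vertical}
 \hat e(s,\theta,w)\in U_i(\epsilon)\iff s\in U_i(\epsilon).
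\end{equation}

Suppose that two distinct points $(s,\theta,0)$ and $(s',\theta',0)$ of $K(2\epsilon,0)\times\{0\}$ have the same image. Then $\mu(s)=\mu(s')$ and $s'=(\theta-\theta')\cdot s$, where $\theta-\theta'$ is a nonzero element of $T^I$ and $I=\{i\mid s\in\bar U_i(2\epsilon)\}$. As $\epsilon\to0$, a subsequence of such pairs $(s,s')$ has constant $I$ and converges to two points of $S_I$ in the same $T^I$-orbit. These two points are distinct. Otherwise freeness would give $\theta-\theta'\to0$, contradicting the injectivity of $e$. So they form a double pair.

We may therefore choose $\epsilon$, and then $\delta>0$, so small that $\hat e$ is defined on
\[
 K(2\epsilon,4\delta)\times\{|w|\leq 9\delta\}
\]
and is injective there with one kind of exception. A point in the part $\{|v|,|x|,|y|<r/2\}$ of a chart may have two preimages, one over each sheet, and near them $\hat e$ is given by the formulas in (c).

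\emph{Step 2: the new cover.}
Write $d(w)=\bigl||w|-5\delta\bigr|$, and define
\begin{align*}
 \hat O&=\{(s,\theta,w)\mid d(w)<4\delta,\ \text{and for each $i$, $s\in U_i(2\epsilon)$ or $|\theta_i|<4\delta$}\},\\
 F&=\hat e\bigl(K(\epsilon,3\delta)\times\{d(w)\leq3\delta\}\bigr),\\
 A_l&=e\bigl(S\times\{|\theta|^2+d(w)^2\leq l^2\delta^2\}\bigr),\qquad l=1,2.
\end{align*}
Then $A_1\subset A_2\subset F\subset\hat e(\hat O)$, the set $F$ is compact, and
\[
 (A_2,A_1)\cong S\times S^1\times(D^{m-1},\tfrac12D^{m-1}).
\]
Let $S''\subset S$ be the union of the neighbourhoods $\{|v|,|y|<r\}$ of the points $p'$. Let $S'$ be the complement in $S$ of their closed neighbourhoods $\{|v|,|y|\leq r/2\}$. By Step 1, $\hat e$ embeds the part of $\hat O$ over $S'$ and the part over $S''$. Call the images $O'$ and $O''$. The rotation of $w$ defines a free circle action on each of $O'$, $O''$ and $\Int A_2$.

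The new cover of $N$ consists of the sets
\[
 U_i(\epsilon)\setminus F\quad(1\leq i\leq\rho),\qquad O'\setminus A_1,\qquad O''\setminus A_1,\qquad \Int A_2.
\]
The first $\rho$ sets carry the old actions, and the last three carry the rotation of $w$.

\emph{Step 3: verification.}
On $U_i(\epsilon)$ the $i$th circle acts by translating $\theta_i$. By \eqref{eq:vertical}, the definitions of $F$, $O'$ and $O''$ put no condition on $\theta_i$ there. So this circle preserves the intersections of $U_i(\epsilon)$ with $F$, $O'$, $O''$ and each $U_j(\epsilon)$, and it commutes with the rotations of $w$. Its new domain $U_i(\epsilon)\setminus F$ is disjoint from $A_2$.

Now consider the rotation of $w$ on one of $O'$, $O''$ or $\Int A_2$. By \eqref{eq:vertical} it preserves membership in each $U_i(\epsilon)$. Each of $O'$, $O''$, $F$, $A_1$ and $\Int A_2$ has the form $\hat e(\Lambda)$, where $\Lambda$ is invariant under rotation of $w$. Let $q=\hat e(a)$ be a point, with $a$ the preimage that defines the action, and suppose that $q\in\hat e(\Lambda)$. If $a\in\Lambda$, the orbit of $q$ stays in $\hat e(\Lambda)$. Otherwise $q$ lies in a chart and has a second preimage $a'\in\Lambda$, over the other sheet. By (c), the action rotates the last two coordinates of $y$ or of $x$. It therefore changes only the coordinate $s$ of $a'$, and it preserves $v$, $|x|$ and $|y|$. Membership in $\Lambda$ depends on $s$ only through these quantities, so the orbit again stays in $\hat e(\Lambda)$. This proves that the members of the cover and their intersections are invariant.

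Near a point where two rotations of $w$ are defined, either they coincide, or one rotates two coordinates of $x$ and the other two coordinates of $y$. In both cases they commute. The distinct generators present at a point are some of the fields $\partial/\partial\theta_i$ and at most two nowhere vanishing angular fields in complementary variables. They are linearly independent, which gives condition (ii) of Definition \ref{def:polarized}.

Finally, $A_1$ meets no member other than $\Int A_2$. The submanifold $e(S\times\{(0,5\delta)\})$ is a parallel copy of $S$, and the coordinates on $D^{m-1}$ can be chosen so that its product framing is homotopic to the given one.
\end{proof}

\subsection{The surgery}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
By Proposition \ref{prop:engulf}, we may treat each sphere separately inside $S^{m-1}\times S^1\times D^{m-1}$. Let $u$ be the coordinate on $D^{m-1}$. The surgery replaces $S^{m-1}\times D^m$ by $D^m\times S^{m-1}$, where $D^m\subset S^1\times\{|u|<1/4\}$ is a small round ball centred at $(1,0)$. Keep the rotation of $S^1$ on the part $\{|u|>1/3\}$. Let $P$ be the result of the surgery on the part $\{|u|<1/2\}$. It remains to cover $P$.

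Suppose that $m$ is even. On the complement of $D^m\times S^{m-1}$ in $P$, use the Hopf action on the first factor $S^{m-1}$. On a small neighbourhood of $D^m\times S^{m-1}$, use the Hopf action on the second factor. The overlaps are $S^{m-1}\times S^{m-1}\times(0,1)$ and $\{1/3<|u|<1/2\}$, and a $2$-torus acts freely on each.

Suppose that $m$ is odd. Let the circle act by scalars on $\bR^{m-1}=\bC^{(m-1)/2}$, hence on $D^{m-1}$ and on $S^{m-1}\subset\bR\times\bR^{m-1}$. Take the diagonal action on $S^{m-1}\times S^1\times D^{m-1}$ that is trivial on $S^1$. It is linear on both factors of $S^{m-1}\times D^m$, so it induces an action on $P$. On $\{1/3<|u|<1/2\}$ it commutes with the rotation of $S^1$, and the two actions are independent.

This action on $P$ is free outside its fixed set, which is a closed $1$-manifold disjoint from $\{|u|\geq1/3\}$. The action makes the normal bundle of the fixed set a complex vector bundle, and such a bundle over a circle is trivial. So each fixed circle has an invariant neighbourhood $S^1\times D^{2m-2}$, with the scalar action on the disc. On this neighbourhood use the rotation of $S^1$, and on the complement of the fixed set use the diagonal action.
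\end{proof}

\section{The $T$-structure of a complex boundary}

We fix $M$, $B$ and $\xi$ as in Theorem \ref{thm:main}, and we replace $B$ by a homotopy equivalent open subset of a Euclidean space. We begin with a free $T$-structure on a space of matrices. We then pull it back to a manifold that is $\xi$-bordant to $M$, and we improve the connectivity of that manifold until Theorem \ref{thm:surgery} applies.

\subsection{A $T$-structure on a sphere of matrices}
Let $k\geq m$, and write $\sigma_1\geq\cdots\geq\sigma_k$ for the singular values of a complex $k\times k$ matrix $A$. Let $\bD$ be the ball $\{\tr A^*A\leq 4k\}$ and $\bS$ its boundary, on which $\sigma_1\geq2$. For $1\leq j\leq\rho$, put
\[
 U_j=\{A\in\bS\mid\sigma_j>\max(\sigma_{j+1},1)\}.
\]
For $A\in U_j$, let $P_j(A)$ be the spectral projection of $A^*A$ for its $j$ largest eigenvalues. It depends smoothly on $A$. The $j$th circle acts on $U_j$ by
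\[
 z\cdot A=A\bigl(1+(z-1)P_j(A)\bigr),\qquad |z|=1.
\]
The second factor is unitary and commutes with $A^*A$. Hence the actions preserve $A^*A$ and commute with each other. An element $(z_i)\in T^I$ multiplies the restriction of $A$ to the eigenspace of $\sigma_i^2$, for $i\in I$, by $\prod_{l\in I,\,l\geq i}z_l$. So $T^I$ acts freely on $\bigcap_{i\in I}U_i$.

Let $\bS'=U_1\cup\cdots\cup U_\rho$. A matrix in $\bS$ whose largest singular value has multiplicity $j\leq\rho$ lies in $U_j$. Therefore
\[
 \bS\setminus\bS'=\{A\in\bS\mid\sigma_1=\sigma_{m-1}\}.
\]

\begin{lemma}\label{lem:connected}
The space $\bS'$ is $(m-2)$-connected.
\end{lemma}
\begin{proof}
The matrices in $\bS$ whose largest singular value has multiplicity $l$ form a submanifold of codimension $l^2-1$. Thus $\bS'$ is the complement, in a sphere of dimension $2k^2-1$, of finitely many submanifolds of codimension at least $(m-1)^2-1\geq m$.
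\end{proof}

Let $G=\Gr_k(\bC^k\oplus\bC^k)$ and $g_0=\bC^k\oplus0\in G$. Choose a smooth function $c\colon\bR\to[0,1]$ that equals $1$ near $0$ and vanishes on $[1,\infty)$. Define
\[
 \Phi\colon\bD\lra G,\qquad \Phi(A)=\{(c(A^*A)x,Ax)\mid x\in\bC^k\}.
\]
If $Ax=0$ then $c(A^*A)x=x$, so this subspace has dimension $k$ and $\Phi$ is smooth. Let $Z\subset G$ be the Schubert variety of subspaces that meet $0\oplus\bC^k$ in dimension at least $m-1$. It has real codimension $2(m-1)^2>2m$.

\begin{lemma}\label{lem:Phi}
The map $\Phi$ is a local diffeomorphism at $0$, and $\Phi^{-1}(g_0)=\{0\}$. On $U_j$ it is invariant under the $j$th circle. Moreover $\Phi(\bS\setminus\bS')\subset Z$.
\end{lemma}
\begin{proof}
For small $A$ the subspace $\Phi(A)$ is the graph of $A$, and $\Phi(A)=g_0$ forces $A=0$. If $A\in U_j$, then $c(A^*A)P_j(A)=0$. So acting by $z$ amounts to substituting $(1+(z-1)P_j(A))x$ for $x$, which does not change the subspace. If $A\in\bS\setminus\bS'$, then $\sigma_{m-1}\geq2$, and the kernel of $c(A^*A)$ has dimension at least $m-1$.
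\end{proof}

Given positive constants $\kappa_1,\ldots,\kappa_\rho$, to be fixed below, put
\[
 \mu_j=\kappa_j\prod_{a\leq j}(\sigma_a^2-1)\prod_{a\leq j<b}(\sigma_a^2-\sigma_b^2)\quad\text{on }U_j,
\]
and $\mu_j=0$ elsewhere. This function is continuous, semialgebraic and invariant under all the circles. On $U_j$ it is positive. It is also smooth there, being a polynomial that is symmetric in each of two separated groups of eigenvalues of $A^*A$.

We regard the functions and the actions as defined on $Y=\bS'\times B$ and on $Y\times\bR^L$, through the first factor.

\subsection{A model of the bordism class}
Let $W$, $F$ and $\eta$ exhibit $M$ as a complex boundary. For large $k$, the bundle $\eta$ is stably the pullback of the tautological bundle $\gamma$ along a map $g\colon W\to G$ that is constant with value $g_0$ near $M$. Perturb $g$ away from $M$ so that it is transverse to $\Phi$ and to $\Phi|_{\bS}$. Since $\dim W=2m$, we may also assume that it misses $Z$.

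For large $L$, lift $F$ to an embedding of $W$ in $B\times\bR^L$. Together with $g$, this embeds $W$ in $G\times B\times\bR^L$. The normal bundle is identified with the pullback of the bundle
\[
 \zeta=TG\oplus\gamma\oplus\xi\oplus(\text{a trivial bundle})
\]
over $G\times B$. Let $E=(\Phi\times\mathrm{id})^*\zeta$, a bundle over $\bD\times B$. By Lemma \ref{lem:Phi}, the circle actions on $Y$ lift to commuting actions on $E$.

As $\bD$ is contractible, we can fix a stable isomorphism of $E$ with the pullback of $\xi$. It need not be equivariant. Since $\bD\times B$ has codimension zero in a Euclidean space, a submanifold of $\bD\times B\times\bR^L$ whose normal bundle is identified with $E$ becomes a $\xi$-manifold. The same holds for submanifolds of $Y\times\bR^L$ and of $Y\times\bR^L\times[0,1]$.

\begin{definition}
A closed $n$-dimensional submanifold $N\subset Y\times\bR^L$, with an identification of its normal bundle with $E$, is \emph{admissible} if $\mu|_N$ is regular and, for some $t>0$ and all $j$, both $N$ and the identification are invariant under the $j$th circle over $U_j(t)$.
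\end{definition}

An admissible manifold has a free $T$-structure with $m-2$ circles.

\begin{proposition}\label{prop:model}
For a suitable choice of the constants $\kappa_j$, the functions $\mu$ are regular on $Y$, and $M$ is $\xi$-bordant to an admissible manifold.
\end{proposition}
\begin{proof}
Consider the preimage of $W$ under
\[
 \Phi\times\mathrm{id}\colon\bD\times B\times\bR^L\lra G\times B\times\bR^L.
\]
By transversality it is a compact manifold of dimension $2m$ with normal bundle $E$. By Lemma \ref{lem:Phi}, its boundary is the disjoint union of $\{0\}\times M$ and a manifold $N\subset\bS\times B\times\bR^L$. It is therefore a $\xi$-bordism between $M$ and $N$. Since $g$ misses $Z$, the manifold $N$ lies in $Y\times\bR^L$. As the transverse preimage of $W$ under an invariant map, $N$ is invariant, and so is the identification of its normal bundle.

Changing the constants $\kappa_j$ translates each map $v_I$ by an arbitrary vector. By Sard's theorem, for almost all choices $0$ is a regular value of every $v_I$, both on $Y$ and on $N$.
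\end{proof}

\subsection{Surgery on the strata}
We use surgery below the middle dimension in the following form \cite[Theorem 1.2]{Wall}. Suppose that a compact $d$-manifold maps to a complex with finite skeleta, and that its stable normal bundle is identified with a pullback from that complex. Then finitely many surgeries in the interior, compatible with this identification, make the map $\lfloor d/2\rfloor$-connected. Adding a disjoint sphere counts as a surgery.

\begin{proposition}\label{prop:strata}
Every admissible manifold is $\xi$-bordant to an admissible manifold $N$ such that the projection $N_I\to Y_I$ is $(m-|I|)$-connected for every $I$.
\end{proposition}
\begin{proof}
Given $I$, we will make $N_I\to Y_I$ into an $(m-|I|)$-connected map without changing $N_J$ for any $J\not\subset I$. The proposition follows by treating the sets $I$ in order of decreasing size.

The spaces $N_I$ and $Y_I$ are homotopy equivalent to their interiors. The map $N_I^\circ\to Y_I^\circ$ is a map of principal $T^I$-bundles, so it has the same connectivity as
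\[
 \bar N=N_I^\circ/T^I\lra\bar Y=Y_I^\circ/T^I.
\]
Here $\bar N$ is the interior of a compact manifold of dimension
\[
 n-(|I|-1)-|I|=2(m-|I|).
\]
It is embedded in $\bar Y\times\bR^L$ with normal bundle $E/T^I$, so its stable normal bundle is pulled back from $\bar Y$. The space $Y_I^\circ$ is the product of a semialgebraic set with $B$, and so has the homotopy type of a finite complex. The fibration $Y_I^\circ\to\bar Y\to BT^I$ then shows that $\bar Y$ has finite skeleta up to homotopy.

Surgery therefore makes $\bar N\to\bar Y$ an $(m-|I|)$-connected map. As $L$ is large, the trace embeds in $\bar Y\times\bR^L\times[0,1]$ with normal bundle $E/T^I$, as a product near both ends and outside a compact set. Let
\[
 C\subset Y_I^\circ\times\bR^L\times[0,1]
\]
be its preimage, a $T^I$-invariant cobordism starting at $N_I^\circ$. Choose an invariant, relatively compact open set $O\subset Y_I^\circ\times\bR^L$ such that $C$ is a product outside a compact subset of $O$.

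The invariant map $v_I$ is a submersion along the stratum, both on $Y\times\bR^L$ and on $N$. Hence a neighbourhood of $O$ is equivariantly diffeomorphic to $O\times\{|v|<\epsilon\}$, with $v=v_I$, in such a way that $N$, $E$ and the identification of the normal bundle are products. Take $\epsilon$ so small that the closure of this neighbourhood misses $Y_j\times\bR^L$ for $j\notin I$.

Let $\tau(v)\in[0,1]$ be a smooth function of $|v|$ that equals $1$ near $0$, vanishes for $|v|\geq\epsilon/2$, and has nonzero derivative where $0<\tau<1$. If $|I|=1$, this just means $\tau=1$. Inside $O\times\{|v|<\epsilon\}$, replace $N$ by
\[
 N'=\{(q,v)\mid(q,\tau(v))\in C\}.
\]
This is a transverse preimage of $C$ under an equivariant map. So it is a $T^I$-invariant submanifold whose normal bundle is equivariantly identified with $E$. The set $\{(q,v,s)\mid s\in[0,1],\ (q,s\tau(v))\in C\}$, extended by a product, is a $\xi$-bordism from $N$ to $N'$. The stratum of $N'$ indexed by $I$ is the far end of $C$, so it has the required connectivity.

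The change takes place in a compact set that misses $Y_j\times\bR^L$ for $j\notin I$. Thus the strata indexed by $J\not\subset I$ are unchanged, and invariance under the other circles persists after decreasing $t$.

It remains to check regularity for $J\subset I$, when $v_J$ is a surjective linear function of $v$. At a point of $N'$ with $v\neq0$, every vector $(0,\dot v)$ with $\dot v\perp v$ is tangent to $N'$. If $v_J$ vanishes at that point, then $v\in\ker v_J$, so these vectors map onto the target of $v_J$. Near $v=0$ the manifold $N'$ is a product. Hence $N'$ is admissible.
\end{proof}

\begin{lemma}\label{lem:glue}
For $N$ as in Proposition \ref{prop:strata}, the map $N\to B$ is $(m-1)$-connected.
\end{lemma}
\begin{proof}
A map of homotopy pushouts is $d$-connected if it is $d$-connected on the two pieces and $(d-1)$-connected on their intersection \cite[Theorem 6.7.9]{tomDieck}. By induction on the number of pieces, a map between spaces with finite covers by subcomplexes is $d$-connected if it is $(d+1-|I|)$-connected on each intersection indexed by $I$. Apply this to $N=\bigcup N_i$ and $Y=\bigcup Y_i$, with $d=m-1$. It follows that $N\to Y$ is $(m-1)$-connected. So is $Y\to B$, by Lemma \ref{lem:connected}.
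\end{proof}

\subsection{The minimal volume}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:model} and \ref{prop:strata} and Lemma \ref{lem:glue} give a $\xi$-bordism $V$ from a manifold $N$ to $M$, where $N$ has a free $T$-structure with $m-2$ circles and $N\to B$ is $(m-1)$-connected. By surgery in the interior we may assume that $V\to B$ is $m$-connected.

Then $N$, $M$ and $V$ are simply connected, and both pairs $(V,N)$ and $(V,M)$ are $(m-1)$-connected. Lefschetz duality gives $H_i(V,N)\cong H^{2m-i}(V,M)$. So $H_i(V,N)$ vanishes for $i\neq m$ and is free for $i=m$. By Smale's theorem on minimal handle decompositions of simply connected cobordisms of dimension at least six \cite[Theorem 6.1]{Smale}, $V$ is obtained from $N\times[0,1]$ by attaching handles of index $m$ only.

Thus $M$ is the result of surgery on finitely many disjoint framed $(m-1)$-spheres in $N$. Theorems \ref{thm:surgery} and \ref{thm:CG} complete the proof.
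\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:framed} and \ref{cor:stein}]
For Corollary \ref{cor:framed}, let $B$ be a point. The manifold is a complex boundary because $\pi_{2m-1}(MU)=0$ \cite{Milnor}.

For Corollary \ref{cor:stein}, let $B=X$ and $\xi=\nu_X$. The inclusion $\partial X\to X$ is $(m-1)$-connected, and $\partial X$ is zero in $\xi$-bordism. The homotopy sphere $\Sigma$ is stably parallelizable \cite[Theorem 3.1]{KM}. Hence the class of $\partial X\#\Sigma$ comes from the framed bordism of a point, and its image in complex bordism vanishes as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
In even dimensions the Euler characteristic is $2$, so the Chern--Gauss--Bonnet formula bounds the volume from below. In dimensions $1$, $3$ and $5$ every homotopy sphere is standard, by Perelman's theorem in dimension $3$ and by \cite{KM,Smale} in dimension $5$, and the Hopf action is a polarized $T$-structure. In odd dimensions at least $7$ a homotopy sphere is stably parallelizable, and Corollary \ref{cor:framed} applies.
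\end{proof}

\begin{thebibliography}{Gro86}

\bibitem[BQ75]{BQ}
W.~Browder and F.~Quinn, \emph{A surgery theory for $G$-manifolds and stratified sets}, Manifolds---Tokyo 1973, University of Tokyo Press, 1975, 27--36.

\bibitem[Bri66]{Brieskorn}
E.~Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. \textbf{2} (1966), 1--14.

\bibitem[CG86]{CG}
J.~Cheeger and M.~Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. I}, J. Differential Geom. \textbf{23} (1986), 309--346.

\bibitem[EM02]{EM}
Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, American Mathematical Society, 2002.

\bibitem[Gro82]{Gromov}
M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{56} (1982), 5--99.

\bibitem[Gro86]{PDR}
M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

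\bibitem[KM63]{KM}
M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[Kre99]{Kreck}
M.~Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem[Mil60]{Milnor}
J.~Milnor, \emph{On the cobordism ring $\Omega^*$ and a complex analogue. I}, Amer. J. Math. \textbf{82} (1960), 505--521.

\bibitem[PP03]{PP}
G.~P. Paternain and J.~Petean, \emph{Minimal entropy and collapsing with curvature bounded from below}, Invent. Math. \textbf{151} (2003), 415--450.

\bibitem[RS01]{RS}
C.~Rourke and B.~Sanderson, \emph{The compression theorem. I}, Geom. Topol. \textbf{5} (2001), 399--429.

\bibitem[Sma62]{Smale}
S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. \textbf{84} (1962), 387--399.

\bibitem[tD08]{tomDieck}
T.~tom Dieck, \emph{Algebraic topology}, European Mathematical Society, 2008.

\bibitem[Wal99]{Wall}
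C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, American Mathematical Society, 1999.

\end{thebibliography}

\end{document}
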